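\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Bt}{\widetilde{\mathcal{B}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hf}{\hat{\mathcal{H}}_f}
\newcommand{\Hz}{\hat{\mathcal{H}}_f^{(0)}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\alt}{\tilde\alpha_f}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\KK}{K}
\DeclareMathOperator{\Tr}{Tr}
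\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Good splittings and convergent Frobenius manifolds\\ for Landau-Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a holomorphic function on a non-compact Calabi-Yau manifold $X$, whose critical set is compact and belongs to Fujiki's class $\mathcal C$. We assume neither a K\"ahler metric on $X$ nor any condition at infinity. We prove Hodge-to-de Rham degeneration, construct a good splitting, and show that the Barannikov-Kontsevich construction converges. When the critical set is connected, the result is a holomorphic Frobenius manifold with an Euler field, of conformal dimension $\dim X-2\alt$, where $\alt$ is the minimal exponent of $f$. We also show that the harmonic splitting of Li and Wen is not good in general.
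\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the work of K.~Saito \cite{Sai} and M.~Saito \cite{SaiM2}, the unfolding space of an isolated singularity is a holomorphic Frobenius manifold with an Euler field, in the sense of Dubrovin \cite{Du}. Barannikov and Kontsevich \cite{BK,B} attached formal Frobenius manifolds to compact Calabi-Yau manifolds. A common setting for the two theories is a triple $(X,\Omega_X,f)$ in which
\begin{enumerate}
\item[1)] $X$ is a connected non-compact complex manifold of dimension $n$;
\item[2)] $\Omega_X$ is a nowhere vanishing holomorphic $n$-form;
\item[3)] $f$ is a holomorphic function whose critical set $Z$ is compact and non-empty.
\end{enumerate}
The smooth polyvector fields form a dGBV algebra $(\PV(X),\dbar_f,\pa)$. To obtain from it a structure as complete as the one known for isolated singularities, three things must be proved.
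\begin{itemize}
\item \textbf{Degeneration} of the Hodge-to-de Rham spectral sequence. This makes the deformation problem unobstructed.
\item \textbf{Existence of a good splitting} (Definition \ref{def-good}). This provides flat coordinates together with an Euler field.
\item \textbf{Convergence} of the resulting formal series.
\end{itemize}

Li and Wen \cite{LW} proved degeneration when $X$ has a complete K\"ahler metric of bounded geometry, $\Omega_X$ is bounded, and $f$ is strongly elliptic at infinity. Their harmonic splitting gives a formal Frobenius manifold. They left open whether this splitting is good, and with it the existence of an Euler field. Mochizuki \cite{Mo2} has since proved degeneration for every K\"ahler manifold $X$ with $Z$ compact.

We establish all three properties under a hypothesis on the reduced space $Z$ alone. Recall that a compact reduced complex space is in \emph{class $\mathcal C$} if each irreducible component is bimeromorphic to a compact K\"ahler manifold. The following statement collects Proposition \ref{prop-duality} and Theorems \ref{thm-degeneration}, \ref{thm-good} and \ref{thm-Frobenius}.

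\begin{theorem}\label{main}
Let $(X,\Omega_X,f)$ be as above, and assume that $Z$ is in class $\mathcal C$.
\begin{enumerate}
\item[(1)] Hodge-to-de Rham degeneration holds for $(\PV(X),\dbar_f,\pa)$ and for its compactly supported subalgebra. The higher residue pairing is perfect.
\item[(2)] A good splitting exists. It can be chosen so that its grading operator is diagonalizable with rational eigenvalues.
\item[(3)] If $Z$ is connected, the germ at $0$ of $H(\PV(X),\dbar_f)$ is a holomorphic Frobenius supermanifold with flat unit and Euler field. Its tangent algebra at $0$ is $H(\PV(X),\dbar_f)$, and its conformal dimension is
$$d=n-2\alt,$$
where $\alt$ is the minimal exponent of $f$ along $Z$.
\end{enumerate}
\end{theorem}

Stated for differential forms, the degeneration does not need $\Omega_X$. For disconnected $Z$, one obtains the product of the Frobenius manifolds of the components; see Remark \ref{rem-disconnected}. Our splitting is not the harmonic one, and the question of \cite{LW} has a negative answer.

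\begin{theorem}\label{main2}
For $f=z+z^{-1}$ on $\C^*$ with the cylindrical metric, the harmonic splitting of \cite{LW} is not good.
\end{theorem}

This follows from an exact criterion, proved in Appendix \ref{app}. The hypothesis of Theorem \ref{main} holds in the following situations.
\begin{enumerate}
\item[(a)] $X$ is K\"ahler. This covers all the models of \cite{LW}, including the crepant resolutions of Landau-Ginzburg orbifolds. To our knowledge, (2) and (3) are new already in the generality of \cite{LW}.
\item[(b)] $Z$ is Moishezon. For example, $X$ and $f$ may be algebraic with $X$ not quasi-projective. Here $Z$ need not have a K\"ahler neighborhood.
\item[(c)] $\dim Z\le 1$, with $X$ an arbitrary complex manifold.
\end{enumerate}
The formula for $d$ interpolates between two familiar values. It gives $\sum(1-2q_i)$ for a quasi-homogeneous isolated singularity with weights $q_i$, and $\dim Z$ for a Morse-Bott function.

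We do not claim that class $\mathcal C$ is necessary, but some hypothesis on $Z$ is. If $Y$ is the Iwasawa manifold and $f=z^2$ on $Y\times\C$, the spectral sequence is the Fr\"olicher spectral sequence of $Y$, which does not degenerate at $E_1$.

For algebraic $f$, degeneration is the theorem of Barannikov and Kontsevich; see \cite{Sab1,OV} for proofs. The comparison with vanishing cycles that we use has its source in \cite{Sab1,SS} and also appears in \cite{Mo2}. Like \cite{Mo2}, we rely on the theorem of Kashiwara and Kawai \cite{KK}, for which see \cite{Mo1}. The additional observation behind (1) is that this theorem is needed only on K\"ahler models of subvarieties of $Z$, in the manner of \cite{SaiM4}. For (2) we follow M.~Saito's idea \cite{SaiM2} of using the canonical splitting of a mixed Hodge structure, which was carried over to tame functions in \cite{Sab2,DS}. An averaging argument makes the splitting compatible with the pairing.

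The main analytic work is in (3). For isolated singularities the unfolding is given in advance, and the convergence of the Birkhoff factorization goes back to Malgrange \cite{Mal}. In our setting the complex structure is deformed too, also in non-classical directions, and there is no global elliptic theory. We construct a compactly supported homotopy with Gevrey bounds in the formal variable $u$. We then solve the Maurer-Cartan equation by a Newton scheme in which the supports are allowed to grow.

\medskip
\noindent\textbf{Conventions}
\begin{itemize}
\item Commutators are graded, and the Koszul sign rule is understood. Hypercohomology $\HH$ is summed over all degrees, and all choices respect the degree.
\item $\|\cdot\|_s$ is the Sobolev $H^s$-norm. The letter $c$ denotes positive constants that may change from line to line.
\end{itemize}

\section{Hodge theory for Landau-Ginzburg models}

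\subsection{Twisted operators and the higher residue pairing}

On the smooth forms $\A(X)$ put $\dbar_f=\dbar+df\wedge$ and $Q_f=\dbar_f+u\pa$. Contraction with $\Omega_X$ identifies $\PV^{i,j}(X)=\A^{0,j}(X,\wedge^iT_X)$ with $\A^{n-i,j}(X)$. We give this space the degree $j-i$, and let $W$ act on it by $i$. As in \cite{LW}, set
$$
\Omega_f=H(\A(X),\dbar_f),\qquad \Hz=H(\A(X)[[u]],Q_f),\qquad \Hf=\Hz[u^{-1}].
$$
The operator
$$\theta=\nabla_{u\pa_u}=u\pa_u+W-f/u$$
commutes with $Q_f$, so it acts on $\Hf$.

The space $\Omega_f$ is the hypercohomology of $(\Omega_X^\bullet,df\wedge)$, whose cohomology sheaves are coherent and supported on $Z$. It is therefore finite dimensional. By homological perturbation, $\Hz$ is computed by a differential on $\Omega_f[[u]]$ that vanishes at $u=0$. Hence $\operatorname{rank}\Hz\le\dim\Omega_f$, and the following are equivalent: equality holds; $\Hz$ is torsion free; $\Hz\to\Omega_f$ is onto. This is the \emph{Hodge-to-de Rham degeneration}. The same remarks apply to any complex over $\C[[u]]$ of this form.

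We recall the homotopy of \cite{LLS}. Fix a real analytic Hermitian metric on $X$, which exists by \cite{Gr}. On $X\setminus Z$ let $\xi=(df\wedge)^*/|df|^2$. Then $[Q_f,\xi]=\Lambda+u[\pa,\xi]$, where $\Lambda=1+[\dbar,\xi]$ is a unipotent operator of order zero. So
\begin{equation}\label{eq-R}
\RR=\xi\,[Q_f,\xi]^{-1}=\sum_{k\ge0}(-u)^k\,\xi\Lambda^{-1}\big([\pa,\xi]\Lambda^{-1}\big)^k
\end{equation}
satisfies $[Q_f,\RR]=1$. If $\rho\in C_c^\infty(X)$ equals $1$ near $Z$, put $T_\rho=\rho+[Q_f,\rho]\RR$. Then
\begin{equation}\label{eq-T}
1-T_\rho=[Q_f,(1-\rho)\RR].
\end{equation}
Thus $T_\rho$ is a chain map homotopic to the identity. Its values are supported in $\supp\rho$, and it is the identity on any open set where $\rho=1$. In particular, $\A_c(U)\subset\A(X)$ is a quasi-isomorphism for every open $U\supset Z$, both for $\dbar_f$ and for $Q_f$.

For compactly supported polyvector fields define
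$$
\Tr(a)=\int_X(a\vdash\Omega_X)\wedge\Omega_X,\qquad \KK_f(a,b)=\Tr\big(a(u)b(-u)\big).
$$
The higher residue pairing $\KK_f$ descends to $\Hz$ and $\Hf$, and satisfies \cite{LLS,LW}
\begin{equation}\label{eq-K}
(u\pa_u+n)\KK_f(a,b)=\KK_f(\theta a,b)+\KK_f(a,\theta b).
\end{equation}

\begin{proposition}[Poincar\'e duality]\label{prop-duality}
The pairing $\Tr(ab)$ on $\Omega_f$ is non-degenerate. If degeneration holds, $\KK_f$ is perfect on $\Hz$.
\end{proposition}
\begin{proof}
This is Serre's argument. Since $\Omega_f$ is finite dimensional, $\dbar_f$ has closed range in the Fr\'echet space $\A(X)$. So the dual of $\Omega_f$ is the cohomology of the transposed complex of compactly supported currents. By the Dolbeault lemma these may be replaced by compactly supported smooth forms. The second assertion follows by reduction modulo $u$.
\end{proof}

By \eqref{eq-T}, all these structures are direct sums over the connected components of $Z$. The function $f$ is constant on each component, and adding a constant to $f$ changes $\theta$ only by a multiple of $u^{-1}$. \emph{From now on, except in Remark \ref{rem-disconnected} and the appendix, $Z$ is connected and in class $\mathcal C$, and $f(Z)=0$.}

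\begin{lemma}\label{lem-unit}
Evaluating the $\PV^{0,0}$-component at a point of $Z$ defines a non-zero functional $\epsilon:\Omega_f\to\C$, independent of the point. An element $a$ of degree $0$ with $\epsilon(a)\ne0$ is a unit of the algebra $\Omega_f$.
\end{lemma}
\begin{proof}
If $\dbar_fa=0$, then $\dbar a^{0,0}$ vanishes at the points of $Z$. So $a^{0,0}$ is holomorphic on a resolution of each component of $Z$, and hence constant on $Z$. The constant is $0$ if $a$ is exact, and $1$ if $a=1$. If it is non-zero, then $a$ has a closed inverse on a neighborhood $U$ of $Z$. Restriction to $U$ is an isomorphism on cohomology.
\end{proof}

\subsection{Hodge modules with support in class $\mathcal C$}

Say that a pure Hodge module $M$ of weight $w$ with compact support has \emph{property (P)} if all the maps $\HH^k(F_p\DR M)\to\HH^k(\DR M)$ are injective, and their images define a Hodge structure of weight $w+k$. We use three known results.
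\begin{enumerate}
\item[(H1)] \cite[Theorem 3.21]{SaiM3} A polarizable pure Hodge module is a direct sum of modules with strict support. Those with strict support $Y$ correspond to polarizable variations of Hodge structure, with quasi-unipotent local monodromy, on dense Zariski open subsets of $Y$.
\item[(H2)] \cite[Th\'eor\`eme 5.3.1]{SaiM1}, \cite{De2} Let $\pi$ be projective and $M$ polarizable of weight $w$. Then $\mathcal H^j\pi_*M$ is polarizable of weight $w+j$, and $\pi_*M\simeq\bigoplus_j\mathcal H^j\pi_*M[-j]$ compatibly with $F$ and the rational structure.
\item[(H3)] \cite[Theorem 1]{KK}, \cite[\S\S1.1--1.2]{Mo1} On a compact K\"ahler manifold, the Hodge module that extends a polarizable variation of Hodge structure on the complement of a simple normal crossing divisor has property (P).
\end{enumerate}

\begin{proposition}\label{prop-strict}
Let $M$ be a graded-polarizable mixed Hodge module on $X$ supported in $Z$. Then the maps $\HH(F_p\DR M)\to\HH(\DR M)$ are injective, and $\HH(\DR M)$ carries a mixed Hodge structure, functorial in $M$.
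\end{proposition}
\begin{proof}
Suppose first that $M$ is pure with strict support $Y\subset Z$. Closed subspaces of spaces in class $\mathcal C$ are in class $\mathcal C$ \cite{Fu,Va}, so $Y$ is bimeromorphic to a compact K\"ahler manifold $Y'$. After blowing up $Y'$ we have a morphism $Y'\to Y$. By Hironaka's Chow lemma \cite{Hi} and resolution of singularities, there is a projective modification $\pi:\tilde Y\to Y$, with $\tilde Y$ smooth, that factors through $Y'$. Then $\tilde Y$ is projective over $Y'$, hence K\"ahler.

Blowing up further, we may assume that the variation of Hodge structure of $M$ is defined on the complement of a simple normal crossing divisor in $\tilde Y$. Let $\tilde M$ be its extension to $\tilde Y$. By (H1) and (H2), $M$ is a direct summand of $\pi_*\tilde M$. By (H3), $M$ has property (P).

In general, each weight graded piece of $M$ has property (P). Thus $R\Gamma(X,M)$ is a mixed Hodge complex, and \cite[Scholie 8.1.9]{De1} applies.
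\end{proof}

\subsection{Hodge-to-de Rham degeneration}

Let $\Bt=\OO_X[u,u^{-1}]$, with the connection $d+u^{-1}df$, the filtration $F_p\Bt=u^{-p}\OO_X[u]$, and the operator $\theta=u\pa_u-f/u$. The submodule $\B=\OO_X[u^{-1}]$ is the direct image of $\OO_X$ under the graph of $f$. In the usual notation, $\pa_t=-u^{-1}$, $t=-u\theta$ and $\pa_tt=\theta$. We need the following properties of the Kashiwara-Malgrange filtration of $\B$ and the microlocal $V$-filtration of $\Bt$. They are due to M.~Saito \cite{SaiM1,SaiM3,SaiM5}; see \cite[\S\S1.1, 1.5]{MSS}.
\begin{enumerate}
\item[(V1)] $V$ is an exhaustive decreasing filtration of $\Bt$ by $\theta$-stable $\mathcal D_X$-submodules, discretely indexed by $\Q$. One has $uV^\alpha=V^{\alpha+1}$ and $\OO_X\subset V^{>0}$. The operator $N=\theta-\alpha$ is nilpotent on $\Gr_V^\alpha$.
\item[(V2)] $V^\alpha\Bt=V^\alpha\B\oplus u\OO_X[u]$ for $\alpha<1$. The sheaves $F_pV^\alpha\B$ are $\OO_X$-coherent, and $F$ is a good filtration on $\Gr_V^\alpha\B$. For $\alpha>0$, the map $u\theta:F_pV^\alpha\B\to F_pV^{\alpha+1}\B$ is bijective.
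\item[(V3)] Up to a shift of $F$, the sum $\bigoplus_{-1<\alpha\le0}(\Gr_V^\alpha\Bt,F)$ underlies the graded-polarizable mixed Hodge module $\varphi$ of vanishing cycles, which is supported in $Z$. The summands are the eigenspaces of the semisimple part of the monodromy, which is an automorphism of $\varphi$. A non-zero multiple of $N$ is a morphism $\varphi\to\varphi(-1)$.
\end{enumerate}
The \emph{minimal exponent} $\alt$ is the largest $\alpha$ such that $1\in V^\alpha\Bt$ at every point of $Z$. Equivalently, $-\alt$ is the largest root of the reduced Bernstein-Sato polynomials of $f$ at these points \cite{SaiM5}.

We restrict all sheaves to the compact set $Z$. Let $\M=\DR\Bt$, whose terms $\Omega_X^i\otimes\Bt$ carry $V$ and the filtration $F_p=\Omega_X^i\otimes F_{p+i-n}\Bt$. Put $\M_0=F_0\M$, so that $\M_0\subset V^{\alt}\M$. Multiplication by $u^{n-i}$ on $i$-forms gives
$$(\Omega_X^\bullet[u],\,ud+df\wedge)\cong\M_0,$$
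and it matches the two operators called $\theta$. By the Dolbeault lemma and finite dimensionality,
\begin{equation}\label{eq-limit}
\Hz=\varprojlim_k\HH(\M_0/u^k\M_0).
\end{equation}

\begin{lemma}\label{lem-acyclic}
The complex $V^{p+1/2}\Gr_0^F\M$ is acyclic for all large integers $p$.
\end{lemma}
\begin{proof}
For $p\ge n$, (V1) and (V2) identify it with $I=\Gr_p^F\DR(V^{1/2}\B)$. This is an $\OO_X$-linear complex of coherent subsheaves of the $\Omega_X^i$. Since $u\theta$ acts on $\Gr^F\B$ as $-f$, (V2) gives
$$I/fI=\Gr_p^F\DR(V^{1/2}\B/V^{3/2}\B).$$
For a good filtration, $\Gr_p^F\DR$ is acyclic for large $p$, uniformly on compact sets. Multiplication by $f$ is injective on $I$, so it is surjective on the cohomology sheaves of $I$. These are coherent and $f(Z)=0$, so they vanish by Nakayama's lemma.
\end{proof}

Let $C^\alpha=\HH(\Gr_V^\alpha\M)$. By Proposition \ref{prop-strict} and (V3), the filtration $F$ is strict on these complexes, so $F_0C^\alpha=\HH(\Gr_V^\alpha\M_0)$ is a subspace of $C^\alpha$. Put
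$$
\sC=\bigoplus_\alpha C^\alpha,\qquad \sC_0=\bigoplus_\alpha F_0C^\alpha .
$$
We have $F_0C^{\alpha+p}=u^pF_pC^\alpha$. This space is zero for $p\ll0$ and is all of $C^{\alpha+p}$ for $p\gg0$. So $\sC_0$ is a graded free $\C[u]$-module of finite rank, and $\sC=\sC_0[u^{-1}]$.

\begin{theorem}\label{thm-degeneration}
The module $\Hz$ is free, so Hodge-to-de Rham degeneration holds. More precisely:
\begin{enumerate}
\item[1)] $\Hf$ is the space of series $\sum_{\alpha\gg-\infty}x_\alpha$ with $x_\alpha\in C^\alpha$, and $C^\alpha$ is the generalized $\alpha$-eigenspace of $\theta$. We write $V^\beta\Hf$ for the series supported in $\alpha\ge\beta$.
\item[2)] The lowest terms of the elements of $\Hz$ are exactly the homogeneous elements of $\sC_0$.
\item[3)] $\Hz\subset V^{\alt}\Hf$, and $\epsilon$ vanishes on the image of $\Hz\cap V^{>\alt}\Hf$ in $\Omega_f$.
\end{enumerate}
\end{theorem}
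\begin{proof}
Consider the double inverse system $\HH\big(\M_0/(V^\alpha\M_0+u^k\M_0)\big)$. For fixed $k$ and large $\alpha\in\frac12+\Z$, its term is $\HH(\M_0/u^k\M_0)$ by Lemma \ref{lem-acyclic}. For fixed $\alpha$ and large $k$, we have $u^k\M_0\subset V^\alpha\M_0$. So \eqref{eq-limit} becomes
$$\Hz=\varprojlim_\alpha\HH(\M_0/V^\alpha\M_0),$$
compatibly with $u$ and $u\theta$.

The connecting maps between the $V$-graded pieces of $\M$ commute with $\theta$. They vanish, because $\theta$ has a different eigenvalue on each piece. Cohomology on $Z$ commutes with filtered colimits, so
$$\HH(\M/V^\alpha\M)=\bigoplus_{\beta<\alpha}C^\beta,$$
canonically, as a sum of generalized eigenspaces.

Now map the long exact sequence of
$$0\to\Gr_V^\alpha\M_0\to\M_0/V^{>\alpha}\M_0\to\M_0/V^\alpha\M_0\to0$$
to the corresponding sequence for $\M$. Since $F_0C^\alpha\to C^\alpha$ is injective, the connecting maps vanish for $\M_0$ as well. By induction on $\alpha$, the maps
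$$\HH(\M_0/V^\alpha\M_0)\to\HH(\M/V^\alpha\M)$$
are injective. In the limit, $\Hz$ embeds as a closed subspace of the space of series in 1), and 2) holds. In particular $\Hz$ is torsion free. By 2) and successive approximation, $\Hz$ contains every series of sufficiently high order. This gives 1).

The inclusion in 3) follows from $\M_0\subset V^{\alt}\M$. Choose $x\in Z$ with $1\notin V^{>\alt}\Bt_x$. If $g_0+ug_1+\cdots$ lies in $V^{>\alt}\Bt_x$, then so does $g_0$, because $u\OO_X[u]\subset V^{\alt+1}\Bt$. Hence $g_0(x)=0$. So evaluation at $x$ factors through $\HH(\M_0/V^{>\alt}\M_0)$, which proves the last assertion.
\end{proof}

\subsection{Good splittings}

\begin{definition}[\cite{Sai,LW}]\label{def-good}
A section $\sigma$ of $\Hz\to\Omega_f$ is a \emph{splitting} if $\KK_f(\sigma a,\sigma b)=\Tr(ab)$ for all $a,b$. It is \emph{good} if moreover $\theta$ preserves $B[u^{-1}]$, where $B=\sigma(\Omega_f)$. In that case $\theta$ preserves $L=u^{-1}B[u^{-1}]$. The \emph{grading operator} $\mu$ is the operator induced by $\theta$ on $uL/L\cong B\cong\Omega_f$.
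\end{definition}

\begin{theorem}\label{thm-good}
There is a good splitting such that $B\subset\sC$ and $\mu$ is diagonalizable with rational eigenvalues. Moreover, $\Omega_f$ contains a unit $v$ of degree $0$ with $\mu v=\alt v$.
\end{theorem}
\begin{proof}
\emph{Step 1: the pairing on $\sC$.} For $a\in C^\alpha$ and $b\in C^\beta$, equation \eqref{eq-K} reads
$$(u\pa_u+n-\alpha-\beta)\KK_f(a,b)=\KK_f(Na,b)+\KK_f(a,Nb).$$
Iterating, we see that a power of $u\pa_u+n-\alpha-\beta$ kills $\KK_f(a,b)\in\C((u))$. Therefore
\begin{equation}\label{eq-graded}
\KK_f(a,b)\in\C u^{\alpha+\beta-n},\qquad \KK_f(Na,b)+\KK_f(a,Nb)=0,
\end{equation}
where $\KK_f(a,b)=0$ if $\alpha+\beta\notin\Z$. Taking lowest terms gives $\KK_f(\sC_0,\sC_0)\subset\C[u]$.

Choose a homogeneous basis $\bar e_i\in C^{\alpha_i}$ of $\sC_0$, and elements $e_i\in\Hz$ with lowest terms $\bar e_i$. They form a basis of $\Hz$. Write $e_i=\sum_j\bar e_jp_{ji}$. Then $p_{ji}-\delta_{ji}$ involves only powers $u^k$ with $k>\alpha_i-\alpha_j$, so $\det(p_{ji})\in1+u\C[[u]]$. By Proposition \ref{prop-duality}, $\det\KK_f(\bar e_i,\bar e_j)$ is a unit of $\C[[u]]$. It is a monomial by \eqref{eq-graded}, hence a non-zero constant. So $\KK_f$ is perfect on $\sC_0$.

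\emph{Step 2: a self-dual grading.} Consider the operators $D$ on $\sC$ that preserve each $C^\alpha$ and satisfy
\begin{equation}\label{eq-D}
[D,u]=u,\qquad D\sC_0\subset u\sC_0,\qquad [D,N]=-N.
\end{equation}
Such operators exist. Indeed, $\bigoplus_{-1<\alpha\le0}C^\alpha$ is a mixed Hodge structure, by Proposition \ref{prop-strict}. Deligne's bigrading $I^{p,q}$ is functorial, so it respects each $C^\alpha$, and $NI^{p,q}\subset I^{p-1,q-1}$. Let $D$ act on $I^{p,q}\cap C^\alpha$ by $p$ plus a constant, chosen so that $F_kC^\alpha=\bigoplus_{j\ge-k}\ker(D-j)$. Extend $D$ to $\sC$ by the rule $[D,u]=u$.

For any solution $D$ of \eqref{eq-D}, define $D'$ by
$$u\pa_u\KK_f(a,b)=\KK_f(Da,b)+\KK_f(a,D'b).$$
Then $[D',u]=u$ and $D''=D$. By \eqref{eq-graded}, $D'$ preserves each $C^\alpha$, and
$$\KK_f(a,[D',N]b)=-\KK_f([D,N]a,b)=-\KK_f(a,Nb).$$
Perfectness on $\sC_0$ gives $D'\sC_0\subset u\sC_0$. So $D'$ also solves \eqref{eq-D}. These conditions are affine in $D$. Replacing $D$ by $\frac12(D+D')$, we may assume $D=D'$.

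By \eqref{eq-D}, $D$ acts on $u^k\sC_0/u^{k+1}\sC_0$ by the scalar $k$. Hence $D$ is diagonalizable, and $B_0=\ker D$ satisfies
$$\sC_0=B_0[u],\qquad NB_0\subset u^{-1}B_0,\qquad \KK_f(B_0,B_0)\subset\C.$$

\emph{Step 3: the splitting.} Put $L=u^{-1}B_0[u^{-1}]$. It is $\theta$-stable, and it is a graded complement of $\sC_0$ in $\sC$. By Theorem \ref{thm-degeneration} and successive approximation, $\Hf=\Hz\oplus L$, and this decomposition is compatible with $V$. Let $B=\Hz\cap uL$. Then $B$ maps isomorphically to $\Omega_f$, and $uL=B\oplus L$. It follows that $uL=B[u^{-1}]$. Also
$$\KK_f(B,B)\subset\C[[u]]\cap\C[u^{-1}]=\C .$$
So $B$ defines a good splitting. Since $NB_0\subset L$, the operator $\mu$ acts on $B_0\cap C^\alpha\subset uL/L$ by the scalar $\alpha$. The corresponding eigenvectors in $B$ have lowest terms in $C^\alpha$.

Finally, some eigenvector $v$ of degree $0$ has $\epsilon(v)\neq0$. It is a unit by Lemma \ref{lem-unit}. Its eigenvalue is $\alt$ by Theorem \ref{thm-degeneration}, 3).
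\end{proof}

\subsection{A homotopy with Gevrey bounds}

Let $x=\sum x_{I,k}t^Iu^k$ be a formal series with coefficients in a normed space. Here $t$ denotes finitely many even or odd parameters, possibly none. Put
$$
|x|_r=\sum_{I,k}\|x_{I,k}\|\,\frac{r^{|I|+k}}{k!}.
$$
We call $x$ \emph{Gevrey} if $|x|_r<\infty$ for some $r>0$. For series without $u$ this means convergence. The norm $|\cdot|_r$ is submultiplicative, and for Gevrey $x$ it tends to $\|x_{0,0}\|$ as $r\to0$. So a Gevrey series of operators on a Banach space with invertible constant term has a Gevrey inverse. The scalar Gevrey series in $u$ form a discrete valuation ring $\G$ with completion $\C[[u]]$.

Fix an integer $s>n+1$. For a compact set $\Sigma$, let $\A_\Sigma$ be the space of smooth forms supported in $\Sigma$, and $H^s_\Sigma$ its completion.

\begin{proposition}\label{prop-homotopy}
For each compact $\Sigma\subset X$ there are a compact set $\Sigma'$ and operators $h_k:\A_\Sigma\to\A_{\Sigma'}$ of degree $-1$ with the following properties.
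\begin{enumerate}
\item[1)] $h=\sum h_ku^k$ is a Gevrey series of operators $H^s_\Sigma\to H^{s+1}_{\Sigma'}$.
\item[2)] $Q_fh\beta=\beta$ whenever $\beta\in\A_\Sigma[[u]]$ is $Q_f$-exact on $X$.
\item[3)] $\dbar_fh_0\beta=\beta$ whenever $\beta\in\A_\Sigma$ is $\dbar_f$-exact on $X$.
\end{enumerate}
Moreover, $\Hz$ has a basis represented by cocycles in $\A_{\Sigma'}[[u]]$ that are Gevrey for $\|\cdot\|_{s+1}$.
\end{proposition}
\begin{proof}
Enlarge $\Sigma$ so that its interior contains $Z$ and the original set. Choose a smoothly bounded open set $U$ with $\Sigma\subset U\Subset X$.

\emph{Step 1: a Green operator.} Let
$$\Box_u=[Q_f,\dbar_f^*]=\Box_0+u[\pa,\dbar_f^*].$$
It commutes with $Q_f$, and $\Box_0$ is strongly elliptic. A solution of $\Box_0w=0$ in $H^1_0(U)$ satisfies $\dbar_fw=\dbar_f^*w=0$. Its extension by zero satisfies the same equations on $X$, so it is real analytic, and hence zero. Thus the Dirichlet problem for $\Box_0$ on $U$ is uniquely solvable. The same holds for $\Box_u$ when $|u|$ is small. Its Green operator $G$ is holomorphic in $u$ and gains two derivatives. On $\A_\Sigma$ we have
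$$
[Q_f,\dbar_f^*G]=1-S,\qquad S=\dbar_f^*(Q_fG-GQ_f).
$$

\emph{Step 2: cutting off.} Take cutoff functions $\rho$ and $\rho_1$. We require $\rho=1$ near $\Sigma$ with $\supp\rho\subset U$, and $\rho_1=1$ near $Z$ with $\supp\rho_1$ in the interior of $\Sigma$. Put
$$
\sE=T_\rho\dbar_f^*G+(\rho-\rho_1)\RR S,\qquad \sS=T_{\rho_1}S.
$$
By \eqref{eq-T}, $[Q_f,\sE]=1-\sS$ on $\A_\Sigma[[u]]$. We claim that $\sE$ is Gevrey from $H^s_\Sigma$ to $H^{s+1}_{\bar U}$, and that $\sS$ is Gevrey from $H^s_\Sigma$ to $H^{s'}_\Sigma$ for every $s'$.

Only the terms containing $\RR$ need an argument. Let $\beta\in H^s_\Sigma$. In these terms $\RR$ is applied to $\dbar_f^*w$, where $w=G\beta$ on a compact subset of $U\setminus\Sigma$, or $w=(Q_fG-GQ_f)\beta$ on a compact subset of $U\setminus Z$. In both cases $\Box_uw=0$ near that compact set. As a function of the point and of $u$, the form $w$ therefore solves the elliptic system $(\Box_u-\pa_u\pa_{\bar u})w=0$, which has analytic coefficients.

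We use analytic regularity \cite{MN}, whose estimates are uniform on bounded sets of solutions by Baire's theorem. It shows that, in finitely many real analytic charts, the coefficient $w_l$ of $u^l$ extends holomorphically to a fixed complex neighborhood, with bound $c^{l+1}\|\beta\|_s$. By \eqref{eq-R}, the coefficient $\RR_k$ of $u^k$ is, up to a fixed factor, the $k$-th power of a first order operator with analytic coefficients. Cauchy's estimates then bound any fixed number of derivatives of $\RR_k\dbar_f^*w_l$ by $c^{k+l+1}k!\,\|\beta\|_s$. The cutoff functions are applied only afterwards. This proves the claim.

\emph{Step 3: a finite complex.} The constant term $\sS_0$ is a compact operator on $H^s_\Sigma$. Take a small circle around $1$ that separates $1$ from $0$ and from the rest of the spectrum of $\sS_0$. For small $r$, the circle avoids the spectrum of $\sS$ in the Banach algebra of operator series with $|\cdot|_r<\infty$. Define $\Pi$ and $Y$ in this algebra by holomorphic functional calculus. For $\Pi$ use the function equal to $1$ inside the circle and $0$ outside. For $Y$ use the function equal to $0$ inside and $(1-\lambda)^{-1}$ outside. Then $\Pi$ is a projector and
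$$1=\Pi+(1-\sS)Y.$$
Since $\sS$ is smoothing, $\Pi$, $Y$ and the resolvents of $\sS$ preserve $\A_\Sigma[[u]]$. There they commute with $Q_f$, because $\sS$ does. Hence
\begin{equation}\label{eq-Pi}
1=\Pi+[Q_f,\sE Y].
\end{equation}
Also $\Pi$ is $\sS$ times a Gevrey series. So the values of $\Pi$ are smooth and supported in $\supp\rho_1$, and $\Pi$ is Gevrey into every $H^{s'}_\Sigma$.

The constant term $\Pi_0$ has finite rank. The invertible Gevrey series $\Pi\Pi_0+(1-\Pi)(1-\Pi_0)$ conjugates $\Pi_0$ to $\Pi$. So the Gevrey elements in the image of $\Pi$ form a complex $(\sP,Q_f)$ of finite free $\G$-modules, and the whole image is $\hat\sP=\sP\otimes_\G\C[[u]]$.

The map $H(\hat\sP)\to\Hz$ is onto, by \eqref{eq-T} and \eqref{eq-Pi}. It is also injective. Indeed, if $x\in\hat\sP$ is exact on $X$, then a cutoff $T_{\rho'}$ lets us write $x=Q_fy$ with $y\in\A_\Sigma[[u]]$, and then $x=Q_f\Pi y$.

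By Theorem \ref{thm-degeneration}, $H(\sP)$ is therefore free over $\G$, and a basis of it gives the last assertion. A finite free complex over $\G$ with free cohomology splits. So there is a $\G$-linear operator $h_\sP$ on $\sP$ with $Q_fh_\sP Q_f=Q_f$. Put
$$h=\sE Y+h_\sP\Pi .$$
Then 1) holds, and 2) follows from \eqref{eq-Pi}. For 3), let $\beta$ be supported in the original compact set. After a cutoff, $\beta=\dbar_fy$ with $y\in\A_\Sigma$. Now set $u=0$ in $Q_fhQ_fy=Q_fy$.
\end{proof}

\begin{corollary}\label{cor-Gevrey}
For the splitting of Theorem \ref{thm-good}, every element of $B$ is represented by a cocycle that is supported in a compact set and Gevrey for $\|\cdot\|_{s+1}$.
\end{corollary}
\begin{proof}
Let $\mathcal H^\G\subset\Hf$ be the $\G[u^{-1}]$-span of the basis in Proposition \ref{prop-homotopy}. The Gram matrix of $\KK_f$ in this basis is invertible over $\G$. Pairing $\theta$ of a basis element with the basis shows that $\mathcal H^\G$ is $\theta$-stable. Since $\mathcal H^\G$ is $u$-adically dense, it contains a basis of the lattice $V^0\Hf$. In that basis $\theta=u\pa_u+\sum_{j\ge0}M_ju^j$, with Gevrey matrix.

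Suppose that $x\in V^0\Hf$ and that $y=(\theta-\alpha)x$ is Gevrey. For large $k$ we have $\|(k+M_0-\alpha)^{-1}\|\le1$, so
$$\|x_k\|\le\|y_k\|+\sum_{j\ge1}\|M_j\|\,\|x_{k-j}\|.$$
Thus $\sum\|x_k\|u^k$ is dominated coefficientwise by an element of $\G$ times $(1-\sum_{j\ge1}\|M_j\|u^j)^{-1}$, and $x$ is Gevrey. By induction on the order of nilpotence, $C^\alpha\subset\mathcal H^\G$ for $\alpha\geq0$. Hence $B\subset\mathcal H^\G\cap\Hz$, which is the $\G$-span of our basis.
\end{proof}

\section{Deformation theory}

\subsection{The Maurer-Cartan equation}

Let $\{a,b\}=\pa(ab)-(\pa a)b-(-1)^{|a|}a\,\pa b$ be the bracket on $\PV(X)$. Choose cocycles $\gamma_a$ representing a homogeneous basis of $\Omega_f$. Let $t^a$ be the dual graded coordinates, $R=\C[[t]]$, and $\mm\subset R$ the maximal ideal. For $\Gamma\in\mm\PV(X)[[t]]$ of total degree $0$, put
$$
\MC(\Gamma)=\dbar_f\Gamma+\tfrac12\{\Gamma,\Gamma\},\qquad d_\Gamma=\dbar_f+\{\Gamma,-\},\qquad Q_\Gamma=Q_f+[\pa,\Gamma].
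$$
Then
\begin{equation}\label{eq-conj}
e^{-\Gamma/u}Q_fe^{\Gamma/u}=Q_\Gamma+u^{-1}\MC(\Gamma).
\end{equation}
In the next two lemmas, $(d,b,\mathsf h)$ denotes either $(\dbar_f,\{\Gamma,-\},h_0)$ or $(Q_f,[\pa,\Gamma],h)$. The first lemma is the standard passage from degeneration to unobstructedness \cite{BK,Te,KKP}, in the form that we need.

\begin{lemma}\label{lem-flat}
Assume $\MC(\Gamma)\equiv0$ modulo $\mm^m$, and let $J=\mm^l/\mm^{l+m}$.
\begin{enumerate}
\item[1)] Every $d$-cocycle lifts to a $(d+b)$-cocycle modulo $\mm^m$.
\item[2)] The lowest term in $t$ of a $(d+b)$-exact element with coefficients in $J$ is $d$-exact.
\item[3)] Adding a term of order $m$ to $\Gamma$, one can achieve $\MC(\Gamma)\equiv0$ modulo $\mm^{m+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work over $R'=R/\mm^m$. By \eqref{eq-conj} and Theorem \ref{thm-degeneration}, $H(Q_\Gamma)$ has rank $\dim\Omega_f\cdot\dim R'$ over $\C[[u]]$. The $\mm$-adic filtration shows that $\dim H(Q_\Gamma|_{u=0})$ is at most this number. So equality holds, and both maps
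$$H(Q_\Gamma)\to H(Q_\Gamma|_{u=0})\to\Omega_f$$
are onto. By Nakayama's lemma $H(Q_\Gamma)\to\Hz$ is onto, which is 1) for $Q_f$. In particular, $1$ lifts to an invertible cocycle $\zeta$ of degree $0$ for $Q_\Gamma|_{u=0}=d_\Gamma+\pa\Gamma$. Since $(d_\Gamma+\pa\Gamma)(\zeta x)=\zeta\,d_\Gamma x$, we get 1) for $\dbar_f$.

For 2), let $z=(d+b)x$. If $x$ has lower order than $z$, its lowest term is $d$-closed. By 1) we can remove that term by subtracting a cocycle. Repeating this, we may assume that $x$ has order at least that of $z$, and 2) follows.

For 3), let $o$ be the term of order $m$ in $\MC(\Gamma)$. Modulo $\mm^m$ we have $\pa_{t^a}o=\pm d_\Gamma\pa_{t^a}\Gamma$. So $\pa_{t^a}o$ is $\dbar_f$-exact by 2). Hence $o=\frac1m\sum t^a\pa_{t^a}o$ is exact, and we subtract a primitive of $o$ from $\Gamma$.
\end{proof}

\begin{lemma}\label{lem-solve}
Assume in addition that $\Gamma$ is supported in $\Sigma$. If $\beta$ has coefficients in $J$, is supported in $\Sigma$, and is $(d+b)$-exact, then
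$$x=\mathsf h(1+b\mathsf h)^{-1}\beta$$
satisfies $(d+b)x=\beta$.
\end{lemma}
\begin{proof}
The values of $b$ are supported in $\Sigma$, so $y=(1+b\mathsf h)^{-1}\beta$ is defined and supported in $\Sigma$. The element $z=\beta-(d+b)x=y-d\mathsf hy$ is $(d+b)$-exact. If $z\neq0$, its lowest term $z_k=y_k-d\mathsf hy_k$ is $d$-exact by Lemma \ref{lem-flat}. Then $y_k$ is $d$-exact, so $z_k=0$ by Proposition \ref{prop-homotopy}. This is a contradiction.
\end{proof}

The usual Kuranishi iteration is not available here, because each application of $h_0$ enlarges the support. Instead we double the order at each step and cut off in between.

\begin{theorem}\label{thm-MC}
For a suitable choice of the $\gamma_a$, the equation $\MC(\Gamma)=0$ has a solution $\Gamma=\sum t^a\gamma_a+O(t^2)$ whose coefficients are smooth and supported in a fixed compact set, and which converges in $H^{s+1}$.
\end{theorem}
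\begin{proof}
For a small $\delta>0$, let $\Sigma_j$ be the set of points at distance at most $\delta(1-2^{-j-1})$ from $Z$, and let $\Sigma$ be a compact set containing all $\Sigma_j$. Choose cutoff functions $\chi_j$ equal to $1$ near $\Sigma_j$, supported in $\Sigma_{j+1}$, with $\|\chi_j\|_{C^{s+2}}\le c^{j+1}$. The operator $T_j=T_{\chi_j}|_{u=0}$ has order zero, and its norm on $H^{s+1}$ is at most $c^{j+1}$.

Since $s>n$, the bracket is bounded from $H^{s+1}\times H^{s+1}$ to $H^s$. Fix $0<\eta<1$ with the following property: if $\Gamma$ is supported in $\Sigma$ and $|\Gamma|_r\le\eta$ in $H^{s+1}$, then $|bh_0|_r\le\frac12$ on $H^s_\Sigma$, where $b=\{\Gamma,-\}$. This $\eta$ does not depend on $j$.

Take the $\gamma_a$ supported in $\Sigma_0$. Put $\Gamma_0=\sum t^a\gamma_a$, and choose $r_0$ with $|\Gamma_0|_{r_0}\le\eta/2$. Suppose that $\Gamma_j$ is a polynomial of degree less than $m=2^{j+1}$, supported in $\Sigma_j$, such that
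$$\MC(\Gamma_j)\equiv0\ \text{ modulo }\mm^m,\qquad |\Gamma_j|_{r_j}\le\eta(1-2^{-j-1}).$$
Let $\beta$ be the class of $\MC(\Gamma_j)$ with coefficients in $J=\mm^m/\mm^{2m}$. It consists of terms of $\frac12\{\Gamma_j,\Gamma_j\}$, so $|\beta|_{r_j}\le c$ in $H^s$. For $x$ of order at least $m$,
$$\MC(\Gamma_j+x)\equiv\beta+d_{\Gamma_j}x\quad\text{modulo }\mm^{2m}.$$
Repeated use of Lemma \ref{lem-flat}, 3) therefore shows that $\beta$ is $d_{\Gamma_j}$-exact.

The operator $T_j$ is the identity near $\Sigma_j$, so it fixes $\beta$ and commutes with $d_{\Gamma_j}$. By Lemma \ref{lem-solve}, the element
$$x_j=-T_jh_0(1+bh_0)^{-1}\beta,$$
truncated to degrees less than $2m$, satisfies $d_{\Gamma_j}x_j=-\beta$ over $J$. So $\Gamma_{j+1}=\Gamma_j+x_j$ is supported in $\Sigma_{j+1}$ and solves the equation modulo $\mm^{2m}$. Moreover $|x_j|_{r_j}\le c^{j+1}$ in $H^{s+1}$, with $c\ge1$ independent of $j$. Put
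$$r_{j+1}=r_j\big(\eta\,2^{-j-2}c^{-j-1}\big)^{2^{-j-1}}.$$
Since $x_j$ has order at least $2^{j+1}$, we get $|x_j|_{r_{j+1}}\le\eta2^{-j-2}$. This closes the induction. Finally $r=\lim r_j$ is positive, because $\sum(j+1)2^{-j}<\infty$. The limit $\Gamma$ satisfies $|\Gamma|_r\le\eta$.
\end{proof}

\subsection{Higher residue and Frobenius manifold}

Fix $\Gamma$ as in Theorem \ref{thm-MC}, and $B$, $L$, $\mu$, $v$ as in Theorem \ref{thm-good}. We first recall the formal construction of Barannikov \cite{B}, and then prove that it converges.

Let $\zeta_i^0$ be Gevrey cocycles representing a homogeneous basis of $B$, as in Corollary \ref{cor-Gevrey}. With $b=[\pa,\Gamma]$, put
$$
\zeta_i=\zeta_i^0-h(1+bh)^{-1}b\,\zeta_i^0 .
$$
Since $b\zeta_i^0=Q_\Gamma\zeta_i^0$, Lemma \ref{lem-solve} gives $Q_\Gamma\zeta_i=0$. The $\zeta_i$ are Gevrey in $(t,u)$, because $bh$ is a Gevrey series of operators on $H^s_\Sigma$ that vanishes at $t=0$.

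Let $\mathcal E\subset\Hf[[t]]$ be the set of classes $[e^{\Gamma/u}\zeta]$, where $\zeta\in\PV(X)[[u,t]]$ and $Q_\Gamma\zeta=0$. By induction on the order in $t$, the classes $\psi_i=[e^{\Gamma/u}\zeta_i]$ form a basis of $\mathcal E$ over $R[[u]]$. Write $\pa_a=\pa_{t^a}$. The formulas
\begin{align*}
u\pa_a(e^{\Gamma/u}\zeta)&=e^{\Gamma/u}(u\pa_a+\pa_a\Gamma)\zeta,\\
u\theta(e^{\Gamma/u}\zeta)&=e^{\Gamma/u}(u\theta+W\Gamma-\Gamma)\zeta
\end{align*}
show that $u\pa_a$ and $u\theta$ preserve $\mathcal E$. The exponentials cancel in the pairing, so
\begin{equation}\label{eq-cancel}
\KK_f\big([e^{\Gamma/u}\zeta],[e^{\Gamma/u}\zeta_j]\big)=\Tr\big(\zeta(u)\zeta_j(-u)\big)\in R[[u]].
\end{equation}

We have $\Hf[[t]]=\mathcal E\oplus L[[t]]$, since this holds at $t=0$. So there is a unique $R$-linear isomorphism
$$
\omega=1+u^{-1}\Psi(t)+O(u^{-2}):\ B[[t]]\longrightarrow\mathcal E\cap uL[[t]],
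$$
where $\Psi\in\mm\operatorname{End}(B)[[t]]$. It sends a basis of $B$ to a basis of $\mathcal E$. The operators $u\pa_a$ preserve $\mathcal E\cap uL[[t]]$, and $\theta$ maps it into $u^{-1}\mathcal E\cap uL[[t]]$. Hence
\begin{equation}\label{eq-connection}
u\pa_a\omega=\omega\,\Phi_a,\quad \Phi_a=\pa_a\Psi,\qquad \theta\omega=\omega\,\big(\mu-u^{-1}\U(t)\big)
\end{equation}
for some $\U\in\operatorname{End}(B)[[t]]$. Under $B\cong\Omega_f$, the operator $\Phi_a(0)$ is multiplication by $\gamma_a$. For $x,y\in B$, the series $\KK_f(\omega x,\omega y)$ lies in $R[[u]]$ and equals $\KK_f(x,y)$ up to negative powers of $u$. So it equals $\KK_f(x,y)$.

\begin{proposition}\label{prop-convergence}
The series $\Psi(t)$ converges.
\end{proposition}
\begin{proof}
Let $\vartheta=\sum t^a\pa_a$, and define the matrix $A(t,u)$ by $u\vartheta\psi=\psi A$. By \eqref{eq-cancel}, the series $\KK_f(u\vartheta\psi_i,\psi_j)$ and $\KK_f(\psi_i,\psi_j)$ are Gevrey. The second matrix has invertible constant term. So $A$ is Gevrey, and clearly $A(0,u)=0$.

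Write $\omega=\psi(1+M)$, where $M(t,u)$ is a power series with $M(0,u)=0$. By \eqref{eq-connection},
\begin{equation}\label{eq-Birkhoff}
u\vartheta M=(1+M)\,\vartheta\Psi-A(1+M),\qquad \vartheta\Psi=(1+M)^{-1}A(1+M)\big|_{u=0}.
\end{equation}
To a matrix series $x$ attach its majorant $\sum\|x_{I,k}\|\lambda^{|I|}w^k/k!$. The majorant of a product is dominated coefficientwise by the product of the majorants; we write $\ll$ for such domination. The majorant of $x$ is the $w$-derivative of that of $ux$.

Let $a$ and $y$ be the majorants of $A$ and $M$. Then $a$ converges and is divisible by $\lambda$. By \eqref{eq-Birkhoff}, the majorant of $\vartheta\Psi$ is $\ll a(1+y)/(1-y)$, and
$$
\pa_\lambda y\ll\pa_w\left(\frac{2a}{\lambda}\cdot\frac{1+y}{1-y}\right),\qquad y|_{\lambda=0}=0.
$$
By induction on the power of $\lambda$, the series $y$ is dominated by the formal solution of the corresponding equation with the same initial value. That solution converges by the Cauchy-Kowalevski theorem. Hence $y$ converges, and so do $\vartheta\Psi$ and $\Psi$.
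\end{proof}

\begin{theorem}\label{thm-Frobenius}
The germ $(\Omega_f,0)$ is a holomorphic Frobenius supermanifold with flat coordinates $\tau=\Psi(t)v$, flat unit, and tangent algebra $\Omega_f$ at the origin. The vector field
$$E=\U(0)v+(1+\alt-\mu)\tau$$
is an Euler field: $\mathcal L_E(\circ)=\circ$ and $\mathcal L_Eg=(2-d)g$, where $\circ$ is the product, $g$ is the metric, and $d=n-2\alt$.
\end{theorem}
\begin{proof}
The operators $\pa_a$ and $\theta$ commute, so \eqref{eq-connection} gives
\begin{equation}\label{eq-flat}
[\Phi_a,\Phi_b]=0,\qquad[\Phi_a,\U]=0,\qquad\pa_a\U=\Phi_a+[\Phi_a,\mu].
\end{equation}
Since $\KK_f(\omega x,\omega y)$ is constant, each $\Phi_a$ is self-adjoint for $\KK_f$ on $B$. By \eqref{eq-K}, the sum of $\mu$ and its adjoint is $n$.

We have $\pa_a\tau=\Phi_av$, which equals $\gamma_av$ at $t=0$. Since $v$ is a unit and $\Psi$ converges, $\tau$ is a holomorphic coordinate system with values in $B$. Use it to identify tangent vectors with elements of $B$, so that $x=\Phi_xv$. Define
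$$x\circ y=\Phi_xy,\qquad g(x,y)=\KK_f(x,y).$$
The $\Phi_x$ commute and $v$ is cyclic for them. So $\Phi_{x\circ y}=\Phi_x\Phi_y$, and $\circ$ is graded commutative and associative, with constant unit $v$. The metric $g$ is constant and non-degenerate, and it is invariant because $\Phi_x$ is self-adjoint. Since $\Phi=d\Psi$, the tensor $g(x\circ y,z)$ has a graded symmetric derivative, and thus a holomorphic potential. This is a Frobenius structure. At the origin, $\gamma\mapsto\gamma v$ identifies $\Omega_f$ with the tangent algebra.

Put $E=\U v$. By \eqref{eq-flat}, $\U=\Phi_E$. For constant $x$, the same equations and $\mu v=\alt v$ give
$$\pa_xE=\kappa x,\qquad \kappa=1+\alt-\mu .$$
This is the stated formula for $E$. It follows that $\mathcal L_Eg=(2+2\alt-n)g$. Finally, $\pa_x\U=\pa_E\Phi_x+\Phi_{\kappa x}$, so for constant $x,y$,
$$
(\mathcal L_E\circ)(x,y)=\big(\pa_E\Phi_x+\Phi_{\kappa x}+[\Phi_x,\kappa]\big)y=\big(\pa_x\U-[\Phi_x,\mu]\big)y=x\circ y.\qedhere
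$$
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}\label{rem-disconnected}
For disconnected $Z$, the direct sum of the good splittings is good, and the product of the Frobenius manifolds is a holomorphic Frobenius manifold. Each factor has its own conformal dimension, and no choice of good splitting repairs this in general. Take $f=z^2(z-1)^3$ on $\C\setminus\{2/5\}$. Here $\theta$ preserves $\Hz$, so $\mu$ is the same for every good splitting. Its eigenvalues are $\frac12$ at $z=0$, and $\frac13,\frac23$ at $z=1$. No eigenvector of $\mu$ is a unit.
\end{remark}

\appendix
\section{A note on the harmonic splitting}\label{app}

Here we adopt the hypotheses of \cite{LW}: $X$ is K\"ahler with bounded geometry, $\Omega_X$ is bounded, and $f$ is strongly elliptic. We also assume that $|f|$ is bounded by a polynomial in $|\nabla f|$. Let $\A_{f,\infty}$ be the space of forms $x$ with $|\nabla f|^i\nabla^jx\in L^2$ for all $i,j$. It is preserved by $f$ and $\bar f$.

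Let $P$ and $G$ be the harmonic projection and the Green operator of $\Delta_f=[\dbar_f,\dbar_f^*]$, and put $\pa_f=\pa+d\bar f\wedge$. By \cite[\S2]{LW}, these operators preserve $\A_{f,\infty}$, this space computes $\Omega_f$ and $\Hz$, and
$$\Delta_f=[\pa_f,\pa_f^*],\qquad [\pa_f,\dbar_f^*]=0.$$
The splitting of \cite{LW} is
$$\sigma(\phi)=\sum_{k\ge0}(-u\dbar_f^*G\pa)^k\phi,\qquad\phi\text{ harmonic}.$$
On harmonic forms, put $\U=PfP$ and $\W=PWP$. Let $\U^*$ be the $L^2$-adjoint of $\U$.

\begin{proposition}\label{prop-harmonic}
We have $\sigma(\phi)=e^{u\bar f}e^{-u\U^*}\phi$. The splitting $\sigma$ is good if and only if
$$(\ad\U^*)^2\,\U=2[\U^*,\W]\quad\text{and}\quad(\ad\U^*)^2\,\W=0.$$
If $\U$ is diagonalizable, this says that $\U^*$ commutes with $\U$ and with $\W$.
\end{proposition}
\begin{proof}
Let $\mathbb D_u=\dbar_f+u\pa_f=e^{-u\bar f}Q_fe^{u\bar f}$. It kills harmonic forms, and $[\mathbb D_u,\dbar_f^*]=\Delta_f$. Therefore
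\begin{equation}\label{eq-proj}
x=Px+\mathbb D_u\dbar_f^*Gx\qquad\text{whenever }\mathbb D_ux=0.
\end{equation}
This holds both for formal $u$ and for $u\in\C$.

Since $f$ commutes with $\dbar_f$, we have $Pf^kP=\U^k$. Taking adjoints, $\bar f$ commutes with $\dbar_f^*$ and $P\bar f^kP=(\U^*)^k$. So $x=e^{u\bar f}e^{-u\U^*}\phi$ satisfies
$$Q_fx=0,\qquad \dbar_f^*x=0,\qquad Px=\phi .$$
The series $\sigma(\phi)$ satisfies the same three equations. The lowest coefficient of $x-\sigma(\phi)$ would be harmonic with zero harmonic projection. Hence $x=\sigma(\phi)$.

Next, $e^{-u\bar f}\theta e^{u\bar f}=u\pa_u+W-f/u+u\bar f$. By \eqref{eq-proj}, this operator acts on cohomology as
$$u\pa_u+\W-\U/u+u\U^*,$$
which is the $tt^*$-connection of \cite{CV}. It follows that
$$\theta\,[\sigma(\phi)]=\big[\sigma\big(e^{u\ad\U^*}(\W-\U/u)\,\phi\big)\big].$$
So $\sigma$ is good exactly when the positive powers of $u$ cancel, that is,
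$$(k+1)(\ad\U^*)^k\W=(\ad\U^*)^{k+1}\U\qquad\text{for all }k\ge1.$$
The cases $k=1,2$ are equivalent to the stated conditions, and they imply the other cases. If $\U$ is diagonalizable, so is $\ad\U^*$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The function $f=z+z^{-1}$ is a convenient non-degenerate Laurent polynomial, so it satisfies the hypotheses above \cite[\S2.4]{LW}. The harmonic space consists of $1$-forms and has dimension $2$. The eigenvalues of $\U$ are the critical values $\pm2$. Suppose that $\sigma$ is good. By Proposition \ref{prop-harmonic}, there is a harmonic basis $\phi_\pm$ with
$$\U\phi_\pm=\U^*\phi_\pm=\pm2\phi_\pm,\qquad\W\phi_\pm=w_\pm\phi_\pm .$$
Here $w_\pm=\|\phi_\pm^{0,1}\|^2/\|\phi_\pm\|^2$. A harmonic $1$-form of pure type is killed by both $df\wedge$ and $d\bar f\wedge$, so it is zero. Thus $0<w_\pm<1$.

For $u\in\C^*$ and a $1$-form $x$, define the period
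$$I_u(x)=\int_{|z|=1}e^{f/u+u\bar f}\,u^Wx .$$
The operator $e^{f/u+u\bar f}u^W$ conjugates $\mathbb D_u$ to $d$. So $I_u$ kills $\mathbb D_u$-exact forms, and \eqref{eq-proj} gives $I_u(x)=I_u(Px)$ for $\mathbb D_u$-closed $x\in\A_{f,\infty}$. Consequently
$$u\pa_uI_u(\phi_\pm)=I_u\big((W-f/u+u\bar f)\phi_\pm\big)=(w_\pm\mp2/u\pm2u)\,I_u(\phi_\pm).$$
Thus $I_u(\phi_\pm)$ is a constant multiple of $u^{w_\pm}e^{\pm2(u+1/u)}$. It is single valued on $\C^*$, so it vanishes. Hence $I_1$ kills every $\mathbb D_1$-closed $1$-form in $\A_{f,\infty}$.

Now let $\chi$ be a bump function supported in $(-1,1)$ with integral $1$, and put
$$x=e^{-f-\bar f}\chi(\arg z)\,d\arg z .$$
This form is $\mathbb D_1$-closed. It lies in $\A_{f,\infty}$, because $\operatorname{Re}f=(|z|+|z|^{-1})\cos(\arg z)$. But $I_1(x)=1$, a contradiction.
\end{proof}

\end{document}
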